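# Exact return asymptotics for general random walks on lamplighter groups, Diestel–Leader graphs, Baumslag–Solitar groups and Sol lattices

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bartholdi and Woess found the exact asymptotics of the return probabilities of nearest-neighbour walks on Diestel–Leader graphs by diagonalizing them. We show that their formula does not depend on exact solvability. Every irreducible finitely supported random walk, symmetric or not, on $\mathbb Z_q\wr\mathbb Z$, on $BS(1,q)$, or on $\mathbb Z^m\rtimes_B\mathbb Z$ with $B$ hyperbolic satisfies
$$p^{(n)}(e,e)\sim C\rho^n n^{1/6}\exp\big(-\tfrac32(\pi\sigma h)^{2/3}n^{1/3}\big)$$
along its period, with explicit $\rho,\sigma,h$ and with $C>0$. For invariant finite-range walks on $DL(q,r)$ with $q\ne r$, the exponent $1/6$ becomes $-5/6$.

## 1. Introduction

### 1.1 Previous results

Bartholdi and Woess [BW, Theorem 3.15] construct a basis of finitely supported eigenfunctions for simple random walk on $DL(q,r)$. For this walk and its nearest-neighbour variants with drift, they deduce [BW, Theorem 5.4, Corollary 7.5] that, along even $n$,
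$$p^{(n)}(o,o)\sim C\rho^n n^{\gamma}\exp\Big(-\tfrac32\big(\pi\log\min(q,r)\big)^{2/3}n^{1/3}\Big).\tag{1.1}$$
Here $\gamma=1/6$ if $q=r$, and $\gamma=-5/6$ otherwise. Revelle [Re] had obtained the case $q=r$ for one generating set of the lamplighter group.

Later exact spectral computations concern other special operators [BNW, LNW, GS]. Sharp logarithmic asymptotics are known for switch–walk–switch walks on various wreath products [PS1, AP].

For general symmetric walks on lamplighter groups, on $BS(1,q)$ and on polycyclic groups of exponential growth, the best result I know is
$$e^{-Cn^{1/3}}\le p^{(2n)}(e,e)\le e^{-cn^{1/3}}$$
with non-matching constants [Al, HS, CGP, PS2]. For non-symmetric walks on amenable groups, the spectral radius and a ratio limit theorem are given in [DS].

### 1.2 Setting

An automorphism $\beta$ of a locally compact abelian group *contracts* if, for every compact set $C$ and every neighbourhood $O$ of $0$, we have $\beta^kC\subset O$ for all large $k$.

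Let $N_+$ and $N_-$ be nontrivial, second countable, locally compact abelian groups. Let $\alpha=\alpha_+\times\alpha_-$ be an automorphism of $N=N_+\times N_-$ such that $\alpha_+^{-1}$ and $\alpha_-$ contract. Then $\alpha_\pm$ multiplies Haar measure by $e^{\pm h_\pm}$, where $h_\pm>0$. Put $h=\min(h_+,h_-)$. We consider two cases.

* **(I)** $A\le N$ is a discrete cocompact subgroup with $\alpha A=A$, and $K=\{0\}$. Here $h_+=h_-$, because $\alpha$ preserves the covolume of $A$.
* **(II)** $A=N$, and $K$ is a compact open subgroup.

Let $G=A\rtimes\mathbb Z$, with product $(b,k)(b',k')=(b+\alpha^kb',k+k')$. Let $X=G/K$ and $o=K$. The point $(b,k)K$ has *height* $k$.

A *walk* is an irreducible $G$-invariant stochastic matrix $p$ on $X$ such that $p(o,\cdot)$ has finite support. In case (I), this is any finitely supported random walk on the group $G$ whose support generates $G$ as a semigroup.

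The main examples are the following. The first three are of type (I).

1. **Lamplighter groups** $F\wr\mathbb Z$, with $F\neq0$ finite abelian. Take $A=F[t^{\pm1}]$ embedded diagonally in $F((t^{-1}))\times F((t))$, and $\alpha=t$. Then $h=\log|F|$.
2. **Baumslag–Solitar groups** $BS(1,q)$, $q\ge2$. Take $A=\mathbb Z[1/q]$ in $\mathbb R\times\prod_{\ell\mid q}\mathbb Q_\ell$ (product over primes), and $\alpha=q$. Then $h=\log q$.
3. **The groups** $\mathbb Z^m\rtimes_B\mathbb Z$, where $B\in GL_m(\mathbb Z)$ has no eigenvalue of modulus $1$. These include all lattices in the Lie group Sol. Take $N=\mathbb R^m$. Then $h=\sum_i\log^+|\lambda_i(B)|$.
4. **Diestel–Leader graphs**, of type (II). With $\mathbb Z_q=\mathbb Z/q\mathbb Z$, take $N=\mathbb Z_r((t^{-1}))\times\mathbb Z_q((t))$, $K=\mathbb Z_r[[t^{-1}]]\times t\mathbb Z_q[[t]]$ and $\alpha=t$. A point of height $k$ is a finitely supported configuration with $\mathbb Z_q$-lamps at positions $\le k$ and $\mathbb Z_r$-lamps at positions $>k$. Thus $X=DL(q,r)$ as in [BW, §7], and $G$ acts by graph automorphisms. Here $h_+=\log r$ and $h_-=\log q$.

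### 1.3 Results

Let $\nu$ be the law of the height increment of $p$, and let $M(t)=\sum_j\nu(j)e^{tj}$. By irreducibility, $M$ has a unique minimum point $t_0\in\mathbb R$. Put
$$\rho=M(t_0),\qquad \sigma^2=M''(t_0)/\rho .$$

**Theorem 1.** *Let $p$ be a walk of period $d$. For each $z\in X$ there is $C(z)\in(0,\infty)$ such that*
$$p^{(n)}(o,z)\sim C(z)\,\rho^n\,n^{\gamma}\exp\Big(-\tfrac32(\pi\sigma h)^{2/3}n^{1/3}\Big),\qquad 
\gamma=\begin{cases}1/6,&h_+=h_-,\\-5/6,&h_+\ne h_-,\end{cases}$$
*as $n\to\infty$ in the residue class modulo $d$ in which $z$ can be reached from $o$.*

Formula (1.1) is the nearest-neighbour case of Example 4, where $\sigma=1$. Theorem 1 extends it to all $G$-invariant finite-range walks on $DL(q,r)$, and to all generating sets and weights on lamplighter groups.

It also covers Examples 2 and 3. For instance, simple random walk on $BS(1,2)=\langle a,t\mid tat^{-1}=a^2\rangle$ satisfies
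$$p^{(n)}(e,e)\sim C\,n^{1/6}\exp\big(-\tfrac32(\pi\log2)^{2/3}(n/2)^{1/3}\big).$$
To my knowledge, exact asymptotics were not previously known for any generating set of $BS(1,q)$ or of any polycyclic group of exponential growth.

The next theorem describes the edge of the Plancherel measure and extends the eigenbasis theorem of [BW].

**Theorem 2.** *Let $p$ be a symmetric walk, and let $\mathfrak m$ be its spectral measure at $o$.*

(a) *As $\varepsilon\downarrow0$, $\ \log\mathfrak m\{t:|t|\ge(1-\varepsilon)\rho\}\sim-\pi\sigma h/\sqrt{2\varepsilon}$.*

(b) *In case (II), $\ell^2(X)$ has an orthonormal basis of finitely supported eigenfunctions of $p$.*

**Method.** The Fourier transform on $A$ turns $p$ into a family of band matrices on $\mathbb Z$. This correspondence is well known; see [KV, GS, Ar]. The main contribution comes from matrices that are close to the free walk on one long interval, as in Lifshitz's heuristic.

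Each end of that interval changes its effective length by a bounded amount. A related mechanism appears in the physics literature on random chains [NL]. For non-symmetric walks these corrections are complex, so the leading constant could conceivably cancel to zero. Section 4 excludes this.

## 2. Fourier transform and reductions

Replacing $\alpha$ by $\alpha^{-1}$ if necessary, assume $h=h_-\le h_+$. Put $\Delta=e^{h_+-h_-}\geq1$.

### 2.1 The dual groups

Let $V_\pm=\widehat N_\pm$, $V=V_+\times V_-$ and $Y=\widehat A$, written additively. On each of them put $T\chi=\chi\circ\alpha$.

The restriction map $\varpi:V\to Y$ is open and surjective, has discrete kernel, and commutes with $T$. Normalize Haar measure on $Y$ by $|K^\perp|=1$. Normalize $dx\,dy$ on $V$ so that $\varpi$ locally preserves measure. The map $T$ multiplies Haar measure on $V_\pm$ by $e^{\pm h_\pm}$.

For $b=(b_+,b_-)$ and $(x,y)$ in fixed compact subsets of $N$ and $V$, there are $C$ and $\kappa<1$ such that
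$$|x(\alpha^{-k}b_+)-1|+|y(\alpha^kb_-)-1|\le C\kappa^k\qquad(k\ge0).\tag{2.1}$$
Indeed, choose a compact neighbourhood $W$ of $0$ in $N_-$ on which all the characters $y$ in question satisfy $|y-1|\le1$. Choose $m$ with $\alpha^m(W+W)\subset W$. If $b'\in\alpha^{mi}W$, then $b',2b',\dots,2^ib'\in W$, so $|\arg y(b')|\le2^{-i}\pi/3$. This applies to $b'=\alpha^kb_-$ once $k-mi$ exceeds a constant. The other term is symmetric.

In particular, $T^{-1}$ contracts $V_+$ and $T$ contracts $V_-$.

A *box* is a compact neighbourhood $O=O_+\times O_-$ of $0$ in $V$ such that $T^{-1}O_+\subset O_+$, $TO_-\subset O_-$, and $\varpi$ is injective on $T^{-1}O\cup O\cup TO$. There are arbitrarily small boxes: in each factor, take the union of the contracted images of a small compact neighbourhood. Fix a box $U$ such that $U-U$ is also a box, and set
$$D_+=TU_+\setminus U_+,\qquad D_-=T^{-1}U_-\setminus U_- .$$
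These are relatively compact fundamental domains for $T$ on $V_\pm\setminus\{0\}$.

By compactness there is a finite set $A_1\subset A$ such that every $\chi\in K^\perp\setminus\operatorname{int}\varpi U$ is nontrivial on $A_1$.

### 2.2 Reductions

It suffices to prove Theorem 1 under the following hypothesis.

**(H)** *$\nu$ has mean zero, and $p(o,z)>0$ for $z=o$, for $z=(0,\pm1)K$, and for $z=(b,0)K$ with $b\in A_1$.*

*Centering.* Multiply the probability of each step with height increment $j$ by $\rho^{-1}e^{t_0j}$. This gives a centered walk with height variance $\sigma^2$. It multiplies $p^{(n)}(o,(b,k)K)$ by $\rho^{-n}e^{t_0k}$. So we may assume that $p$ is centered. Write $r_n=n^\gamma\exp(-\frac32(\pi\sigma h)^{2/3}n^{1/3})$, and note that $r_{n+1}/r_n\to1$.

*Period.* The group $G$ permutes the $d$ periodic classes by cyclic shifts. Let $G_0\supset K$ be the kernel of this action, and let $m\mathbb Z$ be its set of heights. Then $G_0\cong A_0\rtimes_{\alpha^m}\mathbb Z$, where $A_0=A\cap G_0$ has finite index in $A$. In case (II) we have $A_0=N$, since the groups $\alpha^kK$ generate $N$.

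Thus $p^{(d)}$ is an aperiodic walk on a space $G_0/K$ of the same type. Its parameters are $mh_\pm$ and $d\sigma^2/m^2$, and its time is $n/d$. So $h^2\sigma^2n$ is unchanged, and the theorem for $p^{(d)}$ gives the theorem for $p$ when $z$ is in the class of $o$. The other $z$ follow by conditioning on the first few steps.

*Powers.* If $p$ is centered and aperiodic, then $p^{(s)}$ satisfies (H) for all large $s$. The theorem for these walks gives positive limits $H(z',z)=\lim_np^{(sn)}(z',z)/r_{sn}$. Taking common multiples shows that $H$ does not depend on $s$. Since $p^{(s)}H=H=p^{(s+1)}H$, we have $pH=H$. Hence $p^{(sn+i)}/r_{sn+i}\to H$ for every $i$.

We assume (H) until the end of Section 5. Let $\nu$ be supported in $[-R,R]$.

### 2.3 The matrices $P_\chi$

Define a measure $\mu_j$ on $A$ by spreading each mass $p(o,(b,j)K)$ uniformly over $b+\alpha^jK$. It has compact support and total mass $\nu(j)$, and it is invariant under $K+\alpha^jK$. The random walk $(Z_n,S_n)$ on $G$ with step law $\sum_j\mu_j\otimes\delta_j$ projects to $p$. For $\chi\in Y$ put
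$$P_\chi(k,l)=\int\chi(\alpha^kb)\,\mu_{l-k}(db)\qquad(k,l\in\mathbb Z).$$
Then $P_{T\chi}(k,l)=P_\chi(k+1,l+1)$. Also $P_\chi(k,l)=0$ unless $T^k\chi$ and $T^l\chi$ lie in $K^\perp$.

For $n\ge1$ we have $P_\chi^n(0,k)=\mathbb E[\chi(Z_n);S_n=k]$. Fourier inversion on $A/\alpha^kK$, whose dual $T^{-k}K^\perp$ has measure $\Delta^{-k}$, gives
$$p^{(n)}(o,(b,k)K)=\Delta^k\int_Y\overline{\chi(b)}\,P_\chi^n(0,k)\,d\chi.\tag{2.2}$$
The integrand vanishes outside $K^\perp$.

Call $k$ a *trap* of $\chi$ if $T^k\chi\notin\varpi U$. By (H) and compactness, there is $\delta>0$ with $|P_\chi(0,0)|\le\nu(0)-\delta$ for all $\chi\notin\varpi U$. Hence $P=P_\chi$ satisfies
$$|P(k,l)|\le Q(k,l):=\nu(l-k)-\delta\,\mathbf 1\{k=l\text{ is a trap}\}.\tag{2.3}$$

A *gap* is a pair $(i,j)$ of consecutive traps. Its *length* is $j-i$. Let $\Omega_{ij}$ be the set of $\chi$ that have the gap $(i,j)$.

**Lemma 3.** *Almost every $\chi$ has traps unbounded in both directions. For $L=j-i\ge2$ the following hold.*

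(a) *The map $(x,y)\mapsto\chi=\varpi(T^{-j}x,T^{-i}y)$ is a bijection $D_+\times D_-\to\Omega_{ij}$, with $d\chi=e^{-hL}\Delta^{-j}dx\,dy$. On $\Omega_{ij}$ the matrix $P=P_\chi$ satisfies*
$$|P(k,l)-\nu(l-k)|\le C_0(\kappa^{k-i}+\kappa^{j-k})\qquad(i<k<j).\tag{2.4}$$

(b) *Let $(i',j')\neq(i,j)$ have length $L'\ge2$. In case (I), $|\Omega_{ij}\cap\Omega_{i'j'}|\le Ce^{-h(L+L')}$. In case (II), this intersection is empty.*

(c) *In case (II) there is $j_0$ such that $T^{-j}D_+\times V_-$ misses $K^\perp$ for all $j<j_0$. In both cases, $|\Omega_{ij}\cap K^\perp|\le Ce^{-hL}$.*

*Proof.* For a box $O$, let $B_{s,t}(O)=\{\chi:T^k\chi\in\varpi O\text{ for }s\le k\le t\}$. If $v_k\in O$ lifts $T^k\chi$, injectivity gives $v_{k+1}=Tv_k$. Therefore
$$B_{s,t}(O)=\varpi(T^{-t}O_+\times T^{-s}O_-),\qquad |B_{s,t}(O)|=|O|\,e^{-th_++sh_-}.\tag{2.5}$$
Letting $t\to\infty$ or $s\to-\infty$ proves the first assertion.

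(a) By (2.5), the stated map parametrizes $B_{i+1,j-1}(U)$ by $TU_+\times T^{-1}U_-$, with the stated measure. By injectivity, $j$ is a trap exactly when $x\notin U_+$, and $i$ is a trap exactly when $y\notin U_-$. The estimate (2.4) follows from (2.1).

(b) In case (II), the set $\{k:T^k\chi\in U\}$ is an interval, so the intersection is empty.

In case (I), we may suppose $j\le i'$. Take a box $O$ with $O-O\subset U$. A maximal family of disjoint translates of $B_{j,i'}(O)$ has at most $Ce^{h(i'-j)}$ members. The corresponding translates of $B_{j,i'}(U)$ cover $Y$. Two points of $\Omega_{ij}\cap\Omega_{i'j'}$ in the same translate differ by an element of $B_{i+1,j'-1}(U-U)$, which has measure at most $Ce^{-h(j'-i)}$. Multiply the two bounds.

(c) The projection of the compact set $K^\perp$ to $V_+$ lies in $T^{-j}U_+$ for all sufficiently negative $j$. This gives $j_0$. The measure bound now follows from (a). ∎

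## 3. Band matrices with traps

In this section $P$ is a complex $\mathbb Z\times\mathbb Z$ matrix, with a designated set of traps, that satisfies (2.3). We call $P$ *regular* if its traps are unbounded in both directions and every gap satisfies (2.4).

The matrix $Q$ describes a walk that is killed with probability $\delta$ at each visit to a trap. We also write $\nu$ for the matrix $\nu(l-k)$. Unmarked norms are $\ell^2$ norms or the corresponding operator norms.

All constants and error terms depend only on $\nu,\delta,C_0,\kappa$. The results also apply to reflections and transposes of $P$, after reflecting $\nu$ and enlarging $C_0$. Put
$$E_L=\frac{\pi^2\sigma^2}{2L^2},\qquad s_L(k)=\sqrt{2/L}\,\sin(\pi k/L)\,\mathbf 1_{[0,L]}(k).$$

### 3.1 Norm bounds

**Lemma 4.** *Let $P$ be regular, with all gaps of length at most $L$. As $L\to\infty$:*

(a) $\|P\|\le1-(1-o(1))E_L$.

(b) *If $(0,L)$ is a gap and all other gaps have length at most $L/2$, then every unit vector $f$ satisfies*
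$$\|Pf\|\le1-\big(4-3|\langle f,s_L\rangle|^2-o(1)\big)E_L.$$

*Proof.* Let $e_k=\sum_l\nu(l-k)|f(l)|^2-|Pf(k)|^2$, so that $\sum_ke_k=\|f\|^2-\|Pf\|^2$. With $g=|f|$ we have
$$|Pf(k)|^2\le (Qg(k))^2\le(\nu g(k))^2-\delta^2g(k)^2\mathbf 1_{\rm trap}(k).$$
Hence
$$e_k\ge\nu(0)\nu(1)\,(g(k+1)-g(k))^2+\delta^2g(k)^2\mathbf 1_{\rm trap}(k).$$

For a gap $J=(i,j)$, let $e_J$ and $\|f\|_J^2$ be the sums of $e_k$ and of $|f(k)|^2$ over $i\le k\le j$, with weight $\frac12$ at the endpoints. By Cauchy–Schwarz,
$$|f(k)|^2\le C\big(1+\min(k-i,j-k)\big)e_J\qquad(i\le k\le j).\tag{3.1}$$
We claim that for $J=(0,m)$, as $m\to\infty$,
$$e_J\ge2E_m\big((4-o(1))\|f\|_J^2-3|\langle f,s_m\rangle|^2\big).\tag{3.2}$$

Suppose (3.2) fails along a sequence, normalized by $\|f\|_J=1$. Then $m^2e_J$ is bounded. Let $F_m$ be the piecewise linear function on $[0,1]$ with $F_m(k/m)=\sqrt m\,f(k)$. By (3.1),
$$|F_m(t)|^2\le C\big(m^{-1}+\min(t,1-t)\big).$$
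For $\varepsilon m\le k\le(1-\varepsilon)m$, (2.4) gives
$$e_k=\tfrac12\sum_{a,a'}\nu(a)\nu(a')|f(k+a)-f(k+a')|^2+O(\kappa^{\varepsilon m}).$$
So $F_m$ is bounded in $H^1_{\rm loc}(0,1)$. A subsequence converges weakly there, and uniformly on $[0,1]$, to a function $F$ with $F(0)=F(1)=0$ and $\int|F|^2=1$.

The step function $m^{3/2}\big(f(\lfloor mt\rfloor+a)-f(\lfloor mt\rfloor+a')\big)$ is, up to sign, a sum of $|a-a'|$ translates of $F_m'$ by $O(1/m)$. It therefore converges weakly in $L^2_{\rm loc}$ to $(a-a')F'$. Lower semicontinuity and the sine expansion of $F$ give
$$\liminf m^2e_J\ge\sigma^2\int_0^1|F'|^2\ge\pi^2\sigma^2\Big(4-3\Big|\int_0^1F(t)\sqrt2\sin\pi t\,dt\Big|^2\Big).$$
This contradiction proves (3.2).

Use (3.2) for long gaps and (3.1) for gaps of bounded length. Every gap of length at most $L$ then satisfies $e_J\ge(2-o(1))E_L\|f\|_J^2$. Summing over $J$ gives (a). For (b), use (3.2) on $(0,L)$, and use the last inequality with $L/2$ in place of $L$ on the other gaps. ∎

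### 3.2 One end of a gap

Let $Q_0$ be the matrix $Q$ with a single trap at $0$. Let $\mathcal H$ be the set of matrices with $|P|\le Q_0$ entrywise and
$$|P(k,l)-\nu(l-k)|\le C_0\kappa^k\qquad(k>0).$$
It is compact under entrywise convergence. Put $w(k)=\max(k,0)$.

**Lemma 5.** *For $P\in\mathcal H$ there is a unique solution of $Pu=u$ with $u-w$ bounded. It satisfies $u=\lim_nP^nw$ pointwise and $\|u-w\|_\infty\le C$. There is $a\in\mathbb C$ with $|a|\le C$ and*
$$|u(k)-k-a|\le Ce^{-ck}\qquad(k\ge0).$$
*The number $a$ and each value $u(k)$ are uniformly continuous functions of $P\in\mathcal H$.*

*Proof.* The $\nu$-walk is recurrent, so $Q_0^n1\to0$ pointwise. Thus $P^nf\to0$ pointwise for every bounded $f$. This gives uniqueness.

By the gambler's ruin estimate, the walk from $l\neq0$ hits $0$ before returning to $l$ with probability at least $c/|l|$. Hence
$$\sum_nQ_0^n(k,l)\le C(1+|l|).\tag{3.3}$$
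The function $(P-1)w$ vanishes for $k<-R$, and is $O(k\kappa^k)$ for $k>R$. So $v=\sum_nP^n(P-1)w$ converges absolutely at each site, and $\|v\|_\infty\le C$. Then $u=w+v=\lim P^nw$ solves $Pu=u$.

Let $v_+=v\mathbf 1_{k>0}$. For $k>R$ we have $(1-\nu)v_+(k)=(P-\nu)u(k)$. So $(1-\nu)v_+$ decays exponentially in both directions. Factor
$$1-\sum_j\nu(j)\zeta^j=(2-\zeta-\zeta^{-1})\,\Theta(\zeta).$$
The Laurent polynomial $\Theta$ has no zero on $|\zeta|=1$, so the Fourier coefficients of $1/\Theta$ decay exponentially. Hence the second differences of $v_+$ decay exponentially. Since $v_+$ is bounded, its first differences tend to $0$ exponentially at $+\infty$. Therefore $v_+$ converges exponentially to a limit $a$.

All these bounds are uniform on $\mathcal H$. Together with uniqueness they give continuity of $u(k)$ and $a$. Compactness gives uniform continuity. ∎

### 3.3 One long gap

Let $P$ be regular, with a gap $(0,L)$ and with all other gaps of length at most $\ell$, where $\ell\ge1$.

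Let $P^-$ agree with $P$ in the rows $k\le L/2$ and with $\nu$ in the other rows. Let $P^+$ agree with $P$ in the rows $k>L/2$ and with $\nu$ in the other rows. Lemma 5 and its reflection give solutions of $P^\pm u_\pm=u_\pm$, and bounded numbers $a_\pm$, such that
$$r_-(k):=u_-(k)-(k+a_-)=O(e^{-ck})\qquad(k\ge0),$$
$$r_+(k):=u_+(k)-(L-k+a_+)=O(e^{-c(L-k)})\qquad(k\le L).$$
Let $v_\pm$ be the corresponding solutions for the transpose $P^{\mathsf T}$.

**Proposition 6.** *Suppose $\ell/L\to0$, while $n/L^3$ stays in a compact subset of $(0,\infty)$. There are vectors $\phi,\psi$ such that, uniformly in $k,l\in\mathbb Z$,*
$$P^n(k,l)=\frac{2\pi^2}{L^3}\exp\Big(-nE_L+\frac{n\pi^2\sigma^2}{L^3}(a_-+a_+)\Big)\Big[\phi(k)\psi(l)+o(1)(1+|\phi(k)|)(1+|\psi(l)|)\Big].$$
*They satisfy*
$$\phi(k),\ \psi(k)=\begin{cases}\frac L\pi\sin\frac{\pi k}L+O(1),&0\le k\le L,\\[2pt] O\big(e^{-c\operatorname{dist}(k,[0,L])/\ell}\big),&\text{otherwise.}\end{cases}\tag{3.4}$$
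*If $|k-L|$ stays bounded, then $\phi(k)=u_+(k)+o(1)$ and $\psi(k)=v_+(k)+o(1)$.*

*Proof.* **Step 1: decay outside the gap.** Iterate $|u_-|\le Q|u_-|$ until the walk enters $[0,\infty)$. For $k<0$, this bounds $|u_-(k)|$ by $C$ times the probability that the killed walk from $k$ gets there.

Each time the walk first reaches or passes a trap, it is within distance $R$ of that trap. It then steps back to the trap and is killed with probability at least $\nu(-1)^R\delta$. Traps are at most $\ell$ apart, so $|u_-(k)|\le Ce^{-c|k|/\ell}$. The same argument applies to $u_+$ to the right of $L$.

**Step 2: an approximate eigenvector.** Put $\theta=\pi/(L+a_-+a_+)\in\mathbb C$. The function
$$\frac{M(\beta+\mathrm i\theta)-M(\beta-\mathrm i\theta)}{2\mathrm i\theta}$$
is analytic in $(\beta,\theta^2)$, and equals $M'(\beta)$ at $\theta=0$. Since $M'(0)=0$ and $M''(0)=\sigma^2$, it has a zero $\beta=O(L^{-2})$. For this $\beta$ set
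$$\lambda=M(\beta\pm\mathrm i\theta)=1-\frac{\sigma^2\theta^2}2+O(L^{-4})=1-E_L+\frac{\pi^2\sigma^2}{L^3}(a_-+a_+)+O(L^{-4}).\tag{3.5}$$
Then
$$S(k)=\theta^{-1}e^{\beta k}\sin\theta(k+a_-)=\theta^{-1}e^{\beta k}\sin\theta(L-k+a_+)$$
solves $\nu S=\lambda S$. Define
$$\phi(k)=\begin{cases}u_-(k),&k\le0,\\ S(k)+r_-(k)+e^{\beta L}r_+(k),&0<k<L,\\ e^{\beta L}u_+(k),&k\ge L.\end{cases}$$
Define $\psi$ in the same way from $P^{\mathsf T}$. Step 1 and Taylor expansion give (3.4) and the last assertion of the proposition.

We now estimate $(P-\lambda)\phi(k)$ for $k\le L/2$. The other half is symmetric. For $k\le L/2+R$ we can write $\phi=u_-+g+O(e^{-cL})\mathbf 1_{k>0}$, where
$$g(k)=(S(k)-k-a_-)\mathbf 1_{k>0}=O(L^{-2}|k|^3).$$
There are three ranges.

* For $k<-R$, we have $(P-\lambda)\phi(k)=(1-\lambda)u_-(k)$.
* For $|k|\le R$, we have $(P-\lambda)\phi(k)=O(L^{-2})$.
* For $R<k\le L/2$, we have $(\nu-\lambda)g(k)=-(1-\lambda)(k+a_-)$. Hence
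$$(P-\lambda)\phi(k)=(1-\lambda)r_-(k)+(P-\nu)g(k)+O(e^{-cL})=O(L^{-2}e^{-ck}).$$

Thus $\|(P-\lambda)\phi\|\le CL^{-2}\ell^{1/2}$. Normalize by putting
$$\phi_0=\sqrt2\,\pi L^{-3/2}\phi,\qquad \psi_0=\sqrt2\,\pi L^{-3/2}\psi,\qquad \eta=\ell^{1/2}L^{-7/2}=o(L^{-3}).$$
Then $\|\phi_0-s_L\|+\|\psi_0-s_L\|=o(1)$, and
$$\|(P-\lambda)\phi_0\|+\|(P^{\mathsf T}-\lambda)\psi_0\|\le C\eta .$$
For $\psi_0$ the construction first gives this bound with some $\lambda'$ in place of $\lambda$. Computing $\psi_0^{\mathsf T}P\phi_0$ in two ways shows that $\lambda'-\lambda=O(\eta)$.

**Step 3: the exact eigenvector.** Let
$$\Pi=\frac{\phi_0\psi_0^{\mathsf T}}{\psi_0^{\mathsf T}\phi_0},\qquad P'=\lambda\Pi+(1-\Pi)P(1-\Pi).$$
Then $P-P'=(P-\lambda)\Pi+\Pi(P-\lambda)(1-\Pi)$ has norm $O(\eta)$.

Unit vectors in $\ker\Pi$ are asymptotically orthogonal to $s_L$. By Lemma 4(b), $P'$ has norm at most $1-3E_L$ on $\ker\Pi$. So its resolvent is $O(L^2)$ on the circle $|\zeta-\lambda|=E_L$.

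By the resolvent identity, the Riesz projection $\Pi_0$ of $P$ for this circle exists and satisfies $\|\Pi_0-\Pi\|\le CL^2\eta=o(1)$. It therefore has rank one. Let $\lambda_0$ be the corresponding eigenvalue, and put $\Phi=\Pi_0\phi_0$ and $\Psi=\Pi_0^{\mathsf T}\psi_0$. Then
$$\|\Phi-\phi_0\|+\|\Psi-\psi_0\|\le CL^2\eta,\qquad \Pi_0=(1+o(1))\,\Phi\Psi^{\mathsf T}.$$
From $(\lambda_0-\lambda)\Phi=\Pi_0(P-\lambda)\phi_0$ we get $\lambda_0=\lambda+O(\eta)$. Hence $\lambda_0^n=(1+o(1))\lambda^n$.

Lemma 4(b), applied on the $P$-invariant subspace $\ker\Pi_0$, gives
$$\|P^n-\lambda_0^n\Pi_0\|\le Ce^{-3nE_L}=o(L^{-3}e^{-nE_L}).\tag{3.6}$$

**Step 4: pointwise control.** By (2.3) and the bound $\max_k\nu^{*j}(k)\le C(1+j)^{-1/2}$,
$$\|P^jf\|_\infty\le\|\nu^{*j}\|\,\|f\|\le C(1+j)^{-1/4}\|f\|.$$
Take $f=\Phi-\phi_0$, so that $\|f\|\le CL^2\eta$ and $\|(P-\lambda_0)f\|\le C\eta$. With $m=L^2$, use the identity
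$$\lambda_0^mf=P^mf-\sum_{j<m}\lambda_0^{m-1-j}P^j(P-\lambda_0)f .$$
Since $c\le|\lambda_0|^m\le1$, it gives $\|\Phi-\phi_0\|_\infty\le CL^{3/2}\eta=o(L^{-3/2})$. The same bound holds for $\Psi-\psi_0$. Combining these bounds with (3.5) and (3.6) proves the proposition. ∎

## 4. The boundary constants are positive

Write $P_x=P_{\varpi(x,0)}$ for $x\in V_+$, and $P_y=P_{\varpi(0,y)}$ for $y\in V_-$.

For $y\in D_-$ we have $P_y\in\mathcal H$. Let $a_-(y)$ be its constant $a$ from Lemma 5.

For $x\in V_+\setminus\{0\}$, a translated reflection of $P_x$ lies in $\mathcal H$. Let $u_x$ and $v_x$ be the solutions of $P_xu=u$ and $P_x^{\mathsf T}v=v$ that differ from $\max(-k,0)$ by a bounded function. Put $a_+(x)=\lim_{k\to-\infty}(u_x(k)+k)$. By uniqueness,
$$u_{T^{-j}x}(k)=u_x(k-j),\qquad v_{T^{-j}x}(k)=v_x(k-j),\qquad a_+(T^{-j}x)=a_+(x)+j.\tag{4.1}$$

Define
$$I_+=\int_{D_+}e^{h_+a_+(x)}dx,\qquad I_-=\int_{D_-}e^{h_-a_-(y)}dy .$$
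The integrands are bounded, but in general complex.

**Proposition 7.** *$I_+$ and $I_-$ are strictly positive real numbers.*

*Proof.* We treat $I_-$ and write $h$ for $h_-$. The argument does not use $h_-\le h_+$, so it applies to $I_+$ by reflection.

For $y\in V_-$ and $j\in\mathbb Z$, let $P_{y,j}$ be $P_y$ with its rows $k\le-j$ replaced by zero. Lemma 5 applies to a translate of this matrix, with $C_0$ locally bounded in $y$. It gives continuous functions of $y$,
$$u_j(y,k)=\lim_nP_{y,j}^nw(k),\qquad a_j(y)=\lim_{k\to\infty}(u_j(y,k)-k).$$
By uniqueness,
$$a_j(y)=a_0(T^{-j}y)+j.\tag{4.2}$$

**Step 1: convergence as $j\to\infty$.** For $y\in D_-$ and $j\ge1$, the matrices $P_{y,j}$ lie in one fixed class $\mathcal H$. They converge entrywise to $P_y$. So $a_j\to a_-$ boundedly on $D_-$. We claim that
$$|a_{j+1}(y)-a_j(y)|\le Cj^{-2}\qquad(y\in D_-,\ j\ge1).\tag{4.3}$$

The function $f=u_{j+1}(y,\cdot)-u_j(y,\cdot)$ is bounded and vanishes for $k<-j$. It satisfies $f=P_yf$ for $k>-j$.

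The function $u_{j+1}(y,\cdot)$ vanishes below $-j$ and is uniformly bounded on $[0,R]$. Gambler's ruin therefore gives $|f(-j)|=|u_{j+1}(y,-j)|\le C/j$.

The $Q_0$-walk from any $k>0$ reaches $(-\infty,-j]$ with probability at most $C/j$. Indeed, by (3.3) its expected number of visits to $[0,R]$ is bounded. After each such visit, it reaches $(-\infty,-j]$ before returning to $[0,\infty)$ with probability at most $C/j$.

Iterating $|f|\le Q_0|f|$ now gives $|f(k)|\le Cj^{-2}$ for $k>0$. This proves (4.3).

**Step 2: a telescoping integral.** By (4.2) and a change of variables,
$$\int_{T^{-m}D_-}(e^{ha_1}-e^{ha_0})\,dy=\int_{D_-}(e^{ha_{m+1}}-e^{ha_m})\,dy\qquad(m\in\mathbb Z).$$
The same identity holds with absolute values inside the integrals. As $m\to-\infty$, we have $a_m=m+O(1)$ on $D_-$. As $m\to+\infty$, (4.3) applies. Hence $e^{ha_1}-e^{ha_0}\in L^1(V_-)$, and its integral telescopes to $I_-$.

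By (4.2), the same holds for every difference $e^{ha_{j+1}}-e^{ha_j}$. Thus
$$\int_{V_-}(e^{ha_J}-e^{ha_0})\,dy=J\,I_-\qquad(J\ge1).\tag{4.4}$$
The same estimates show that $\Xi=e^{ha_0}(a_1-a_0)$ is integrable. By (4.2), $\Xi(0)=e^{ha_0(0)}\ne0$.

**Step 3: positive definiteness.** Write $f\succeq g$ if $f-g$ is a positive definite function of $y\in V_-$. Such functions are closed under sums, products and pointwise limits.

Every entry of $P_y$ is positive definite, and $w\ge0$. Expanding $P^n_{y,j}w$ as a sum over paths therefore gives
$$u_{j+1}(\cdot,k)\succeq u_j(\cdot,k)\succeq0.$$
It follows that $a_{j+1}-a_j\succeq0$, and that
$$e^{ha_0}=\lim_ke^{-hk}\exp(hu_0(\cdot,k))\succeq0.$$
In particular $\Xi\succeq0$.

For $k>0\ge l$, let $H_y(k,l)$ be the total $P_y$-weight of the paths from $k$ that are stopped on first entering $(-\infty,0]$ and end at $l$. It is positive definite in $y$. For $J\ge1$, the function $u_J-u_0$ is bounded and is $P_y$-harmonic on $k>0$. By recurrence,
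$$u_J(y,k)-u_0(y,k)=\sum_{l\le0}H_y(k,l)\,u_J(y,l).\tag{4.5}$$
For $J=1$, only the term $l=0$ is present.

Fix $b\in A$. By irreducibility, choose $m\ge1$ with $c_b=p^{(m)}(o,(b,0)K)>0$. Choose $J>Rm$. From $u_J=P_{y,J}^mu_J$ we get
$$u_J(y,0)\succeq P_y^m(0,0)\,u_1(y,0)\succeq c_b\,y(b_-)\,u_1(y,0).$$
The last step uses $P^m_y(0,0)\succeq c_b\,y(b_-)\mathbf 1_{K^\perp}(\varpi(0,y))$, and the fact that $u_1(y,0)$ vanishes wherever this indicator does.

Insert this in (4.5) and let $k\to\infty$. We obtain $a_J-a_0\succeq c_b\,y(b_-)(a_1-a_0)$. Expanding the exponential gives
$$e^{ha_J}-e^{ha_0}\succeq h\,e^{ha_0}(a_J-a_0)\succeq h\,c_b\,y(b_-)\,\Xi(y).$$
A continuous, integrable, positive definite function has nonnegative Fourier transform. So (4.4) yields
$$J\,I_-\ge h\,c_b\int_{V_-}y(b_-)\,\Xi(y)\,dy .$$
As a function of $b_-\in N_-$, the last integral is continuous, nonnegative and not identically zero.

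It remains to show that the projection $A_-$ of $A$ is dense in $N_-$. By cocompactness, $N_-=A_-+W$ for some compact set $W$. Hence $N_-=A_-+\alpha^kW$ for all $k$, and the sets $\alpha^kW$ shrink to $0$. So $A_-$ is dense, and we can choose $b$ for which the integral is positive. ∎

## 5. Proof of Theorem 1

Fix $z=(b,k)K$. Put
$$\Lambda_n(L)=hL+nE_L,\qquad L_*=(n\pi^2\sigma^2/h)^{1/3}.$$
Then $\Lambda_n(tL_*)=hL_*(t+\frac1{2t^2})$. Its minimum is attained only at $t=1$, and equals
$$\tfrac32hL_*=\tfrac32(\pi\sigma h)^{2/3}n^{1/3}.$$

### 5.1 Discarding atypical characters

Call a gap $(i,j)$ *relevant* if $[i,j]$ meets $[-Rn,Rn]$. Let $L_1\ge L_2$ be the two largest lengths of relevant gaps of $\chi$. Put $L_2=1$ if there is only one relevant gap.

Let $\widetilde P_\chi$ be $P_\chi$ with all rows outside the union of the relevant intervals $[i,j]$ replaced by zero. Declare those sites to be traps. For almost every $\chi$ this matrix is regular, and $\widetilde P_\chi^n(0,k)=P_\chi^n(0,k)$.

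We bound $\int_{K^\perp}|P_\chi^n(0,k)|\,d\chi$ using Lemmas 3 and 4(a). A relevant gap of length $L$ has $O(n+L)$ possible positions.

* The set $\{L_1\le L_*/2\}$ contributes at most $e^{-(2h-o(1))L_*}$.
* The set $\{L_1>2L_*\}$ contributes at most $Cne^{-2hL_*}$.
* For $L_*/2<L\le2L_*$, the set $\{L_1=L\}$ contributes at most $Cne^{-\Lambda_n(L)+o(L_*)}$. If we also require $L_2>\varepsilon L_*$, this bound gains a factor $Cne^{-h\varepsilon L_*}$.

So for each fixed $\varepsilon>0$ there is $c_\varepsilon>0$ such that, for large $n$, the complement of
$$\{\,|L_1-L_*|\le\varepsilon L_*,\ \ L_2\le\varepsilon L_*\,\}\tag{5.1}$$
contributes at most $e^{-(3h/2+c_\varepsilon)L_*}$.

Choose $\varepsilon=\varepsilon_n\to0$ so slowly that $\varepsilon_n\ge L_*^{-1/4}$ and the complement of (5.1) contributes at most $n^{-2}e^{-3hL_*/2}$. This contribution is negligible. Put $\ell=\varepsilon_nL_*$.

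On the range $|L-L_*|\le\ell$ we have $\Lambda_n''=(1+o(1))\,3h/L_*$. Since $\ell/\sqrt{L_*}\to\infty$,
$$\Sigma_n:=\sum_{|L-L_*|\le\ell}e^{-\Lambda_n(L)}\sim\sqrt{\frac{2\pi L_*}{3h}}\;e^{-3hL_*/2}.\tag{5.2}$$

### 5.2 The contribution of one gap

Fix $L$ with $|L-L_*|\le\ell$. All estimates below are uniform in $L$.

Let $(i,j)$ be one of the $O(n)$ relevant positions with $j-i=L$. In case (II) we may assume $j\ge j_0$, by Lemma 3(c). Let $\Omega'_{ij}\subset\Omega_{ij}$ be the set on which all other relevant gaps have length at most $\ell$. By Lemma 3(a,b), it corresponds to a subset of $D_+\times D_-$ whose complement has measure $O(ne^{-h\ell})=o(1)$.

Apply Proposition 6 to $\widetilde P_\chi$, translated so that the long gap becomes $(0,L)$. Since $n\pi^2\sigma^2/L^3\to h$, the set $\Omega'_{ij}$ contributes to the integral in (2.2) the amount
$$\frac{2\pi^2}{L^3}e^{-\Lambda_n(L)}\Delta^{-j}\iint\Big[\overline{\chi(b)}\,e^{h(a_-+a_+)}\phi(-i)\psi(k-i)+o(1)(1+|\phi(-i)|)(1+|\psi(k-i)|)\Big]dx\,dy.\tag{5.3}$$
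The integral is over the subset just described, and $\chi(b)=x(\alpha^{-j}b_+)\,y(\alpha^{-i}b_-)$.

Suppose that $|j|\le2L$. Then the rows changed in $\widetilde P_\chi$ are at distance at least $cn$ from the long gap. By (2.1), the matrix seen from $i$ converges entrywise to $P_y$, and the matrix seen from $j$ converges entrywise to $P_x$. Both convergences are uniform in $(x,y)$. Lemma 5 then gives, for each fixed $m$,
$$\begin{gathered}a_-=a_-(y)+o(1),\qquad a_+=a_+(x)+o(1),\\ \phi(L+m)=u_x(m)+o(1),\qquad\psi(L+m)=v_x(m)+o(1).\end{gathered}\tag{5.4}$$

### 5.3 The case $h_+=h_-$

Here $\Delta=1$. We sum the integrals in (5.3) over all positions, using the uniform bounds (3.4).

* The error terms add up to $o(1)\cdot O(L^3+n)=o(L^3)$.
* The main terms with $i>-\sqrt L$ or $j<\sqrt L$ add up to $O(L^{3/2}+\ell)$.
* For the remaining positions, (5.4) applies, and $\chi(b)=1+o(1)$ by (2.1). Moreover $\phi(-i)\psi(k-i)=(L/\pi)^2\sin^2(\pi i/L)+O(L)$. These products sum to $(1+o(1))L^3/(2\pi^2)$.

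So the length $L$ contributes $(I_+I_-+o(1))e^{-\Lambda_n(L)}$. By (5.2) and Proposition 7,
$$p^{(n)}(o,z)\sim I_+I_-\sqrt{\frac{2\pi L_*}{3h}}\;e^{-3hL_*/2}.$$
This is the theorem with $\gamma=1/6$.

### 5.4 The case $h_+>h_-$

Now we are in case (II), with $\Delta>1$ and $j\ge j_0$. Since $-i=L-j$, (3.4) bounds the integrand in (5.3) by $C(1+|j|)^2$. This bound is summable against $\Delta^{-j}$.

By (5.4) and dominated convergence, the length $L$ contributes
$$\frac{2\pi^2}{L_*^3}e^{-\Lambda_n(L)}\big(I_-\,\mathcal J(b,k)+o(1)\big),$$
where
$$\begin{aligned}\mathcal J(b,k)&=\sum_{j\ge j_0}\Delta^{-j}\int_{D_+}\overline{x(\alpha^{-j}b_+)}\,u_x(-j)\,v_x(k-j)\,e^{ha_+(x)}dx\\&=\int_{V_+}\overline{x(b_+)}\,u_x(0)\,v_x(k)\,e^{ha_+(x)}dx .\end{aligned}$$
The second equality uses (4.1). It also uses that $u_x(-j)=0$ for $x\in D_+$ and $j<j_0$, because that row of $P_x$ vanishes. Both expressions converge absolutely. Therefore
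$$p^{(n)}(o,z)=\big(\Delta^kI_-\,\mathcal J(b,k)+o(1)\big)\frac{2\pi^2}{L_*^3}\,\Sigma_n .$$
So the limit $C(z)=\lim p^{(n)}(o,z)/r_n\geq0$ exists for every $z$, with $\gamma=-5/6$.

It remains to show that $C(z)>0$. The function $\mathcal J(\cdot,0)$ is the Fourier transform of the integrable function $u_x(0)v_x(0)e^{ha_+(x)}$. That function does not vanish on $T^{-j}D_+$ for large $j$, since there $u_x(0)$ and $v_x(0)$ equal $j+O(1)$. Hence $\mathcal J(b,0)\ne0$ for some $b\in N=A$.

By Proposition 7, it follows that $C(z')>0$ for some $z'$. For every $m$ we have $C(z)\ge C(z')\,p^{(m)}(z',z)$. Irreducibility gives $C(z)>0$ for all $z$. ∎

## 6. Proof of Theorem 2

(a) We use de Bruijn's Tauberian theorem [BGT, Theorem 4.12.9] in the following form. For a finite measure $\omega$ on $[0,\infty)$ and $c>0$,
$$-\log\int e^{-\tau s}\omega(ds)\sim3(c/2)^{2/3}\tau^{1/3}\quad(\tau\to\infty)$$
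holds if and only if $-\log\omega[0,\varepsilon]\sim c\,\varepsilon^{-1/2}$ as $\varepsilon\downarrow0$.

By Theorem 1, $\mathfrak m$ is supported in $[-\rho,\rho]$. Let $\omega$ be the image of $\mathfrak m|_{\{t\ne0\}}$ under $t\mapsto-\log(|t|/\rho)$. Its Laplace transform is monotone, and at $\tau=2n>0$ it equals $\rho^{-2n}p^{(2n)}(o,o)$. So Theorem 1 gives the first condition with $c=\pi\sigma h/\sqrt2$. The second condition is the assertion.

(b) The definition of $P_\chi$ does not require (H). For $\chi\in V$, let $\mathcal I_\chi=\{k:T^k\chi\in K^\perp\}$. By Plancherel's theorem, the transform
$$\hat f(\chi,k)=\Delta^{k/2}\sum_{b\in N/\alpha^kK}f((b,k)K)\,\overline{\chi(b)}\qquad(k\in\mathcal I_\chi)$$
is unitary from $\ell^2(X)$ onto $\int^\oplus_V\ell^2(\mathcal I_\chi)\,d\chi$. On the fibre over $\chi$, the operator $p$ acts by the matrix $\Delta^{(l-k)/2}P_\chi(k,l)$.

The compact open groups $K_m=\sum_{|i|\le m}\alpha^iK$ increase to $N$. So their annihilators form a neighbourhood base at $0$ in $V$, and each matrix entry is locally constant in $\chi$.

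Consider the open set of all $\chi=(x,y)$ with $x\neq 0$ and $y\ne0$. It has full measure. On it, the sets $\mathcal I_\chi$ are locally uniformly bounded. It is therefore a countable disjoint union of cosets $\chi_0+K_m^\perp$ on each of which the finite set $\mathcal I_\chi$ and the matrix are constant. These matrices are Hermitian, because $p$ is self-adjoint.

For each such coset, take the functions
$$\mathbf 1_{\chi_0+K_m^\perp}(\chi)\,\overline{\chi(b)}\,\xi(k).$$
Here $b$ runs through representatives of $N/K_m$, and $\xi$ runs through an orthonormal eigenbasis of the matrix. Together these functions form an orthogonal basis of eigenvectors. The inverse transform of each one is supported in the image of $(b+K_m)\times\mathcal I_{\chi_0}$ in $X$, which is finite. ∎
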